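\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Hm}{\mathcal H}
\newcommand{\C}{\mathbf C}
\newcommand{\Si}{\Sigma}
\newcommand{\Th}{\Theta}
\newcommand{\n}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\subjclass{53A10, 31C05, 49Q15}

\begin{document}
\title[Harmonic functions on embedded minimal surfaces]
{A sharp Liouville theorem on embedded minimal surfaces with quadratic area growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Si$ be a properly embedded minimal surface in $\R^3$ with finite density
$\Th$ at infinity, none of whose tangent cones at infinity lies in a plane. We
prove that a harmonic function on $\Si$ bounded below by $-c(1+|x|)^\alpha$ with
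$\alpha<1$ is constant. We also prove that the harmonic functions of linear growth
form a space of dimension at most $2\Th+1$, and that they are all affine if no
tangent cone is cylindrical. The exponent and the dimension bound are sharp. No
assumption is made on the topology of $\Si$, or on the multiplicity or uniqueness
of its tangent cones.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

On a complete $n$-manifold of nonnegative Ricci curvature, Cheng-Yau \cite{cy}
proved that harmonic functions of sublinear growth are constant, and Li-Tam
\cite{lt} proved that those of linear growth form a space of dimension at most
$n+1$. Both results are sharp. It is natural to ask for their counterparts on
minimal submanifolds of Euclidean space, where the coordinate functions are
harmonic but the Ricci curvature has the opposite sign.

The known results are not sharp. Bombieri-Giusti \cite{bg} established Harnack's
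inequality on area-minimizing boundaries, which gives a Liouville theorem with
some small growth exponent. For minimal submanifolds of Euclidean volume growth,
Colding-Minicozzi \cite{cm1} bounded the dimension of the harmonic functions of a
given polynomial growth by a large multiple of the density at infinity. Recently,
they proved a Liouville theorem on properly immersed minimal \emph{disks} whose
area in balls of radius $r$ is at most $C_ar^2$ \cite{cm2}. It says that a
harmonic function $u\ge-c(1+|x|^\alpha)$ is constant if
$$\alpha<-\log_2(1-e^{-24C_a}).$$
They observed that the exponent must tend to zero as $C_a\to\infty$, because of the
higher order Enneper surfaces. They also observed that the catenoid rules out such
a theorem for general topology, even for embedded surfaces in $\R^3$.

This leaves the question of which embedded minimal surfaces have the Liouville
property, and with which exponent. We show that, under quadratic area growth, the
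property can fail only for surfaces which share with the catenoid a planar tangent
cone at infinity. On all the others it holds for every exponent below $1$, whatever
the genus and the density.

Let $B_r$ be the ball of radius $r$ about the origin. Throughout the paper, $\Si$
is a connected, properly embedded minimal surface in $\R^3$ without boundary, and
$$\Th=\lim_{r\to\infty}\frac{\Hm^2(\Si\cap B_r)}{\pi r^2}<\infty .$$
We call $\Si$ \emph{non-planar at infinity} if none of its tangent cones at
infinity is supported in a plane. This is automatic if $\Th$ is not an integer.
Examples are Scherk's singly periodic surfaces and Karcher's saddle towers
\cite{ka}.

\begin{thm}\label{main1}
Let $\Si$ be non-planar at infinity. If $u$ is harmonic on $\Si$ and
$u\ge-c(1+|x|)^\alpha$ for some constants $c>0$ and $\alpha<1$, then $u$ is
constant.
\end{thm}

\begin{rem}
The coordinate functions show that $\alpha=1$ is not allowed. The catenoid shows
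that the hypothesis on the tangent cones cannot be dropped. Neither can
embeddedness: the Jorge-Meeks trinoid \cite{jm} is asymptotic to three distinct
planes and carries nonconstant harmonic functions of logarithmic growth.
\end{rem}

Let $\mathcal L(\Si)$ be the space of harmonic functions $u$ on $\Si$ such that
$u=O(|x|^{1+\varepsilon})$ for every $\varepsilon>0$. A cone is \emph{cylindrical}
if it is invariant under the translations along some line.

\begin{thm}\label{main2}
Let $\Si$ be non-planar at infinity. Then
$$\dim\mathcal L(\Si)\le2\Th+1,$$
and equality holds for the saddle towers. If no tangent cone of $\Si$ at infinity
is cylindrical, then $\mathcal L(\Si)$ consists of the restrictions of affine
functions.
\end{thm}

We pass from one-sided to two-sided bounds by the following Harnack inequality,
which does not require $\Si$ to be minimizing or stable.

\begin{thm}\label{main3}
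Let $\Si$ be non-planar at infinity. There are constants $r_0$ and $C_\Si$ such
that, for $r\ge r_0$, every positive harmonic function $v$ on $\Si\cap B_{6r}$
satisfies
$$\sup_{\Si\cap B_r}v\le C_\Si\inf_{\Si\cap B_r}v .$$
\end{thm}

Let us describe the proofs. On a regular minimal cone in $\R^{n+1}$, the Liouville
theorem for all exponents below $1$ amounts to the bound $\lambda_1\ge n$ on the
link. For embedded links this is Yau's conjecture, and the estimate of Choi-Wang
\cite{cw} gives $\lambda_1\ge n/2$. In our setting the link is a singular geodesic
net in $S^2$. It is dual to a convex polytope, and $\lambda_1=1$ is a form of
Minkowski's inequality for mixed volumes. This fact is due to Lov\'asz \cite{lo}
and Izmestiev \cite{iz}, and was formulated on metric graphs by Shenfeld-van Handel
\cite{sv}.

The main work is to transfer this fact from the cone to $\Si$. A priori, a limit of
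harmonic functions could take different values on two sheets that cross, or on the
several sheets that converge to one face. Bombieri-Giusti \cite{bg} and
Ding-Jost-Xin \cite{djx} prove Poincar\'e inequalities by a compactness argument in
which a counterexample splits the limit into pieces, and in \cite{djx} the pieces
are stationary. We use this argument too. However, our cones may well be
decomposable, as a pair of planes is. In \S4 we show that no such splitting is
induced by the embedded surfaces themselves. Splittings into different cones are
excluded by a local form of Reilly's formula \cite{re}, the tool of \cite{cw}.
Splittings into multiples of the same cone are excluded by inserting a stable
surface between the pieces, a device of Meeks-Yau \cite{my} that was used in a
similar way by Hoffman-Meeks \cite{hm} and Ros \cite{ro}. Here the pieces meet along
a set of small capacity, which we handle in \S3. The theorems are proved in
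\S\S5--7.

\begin{rem}
When cylindrical tangent cones occur, we do not decide whether a harmonic function
which is merely $o(|x|)$ must be constant. We prove nothing about surfaces with a
planar tangent cone, or about Yau's conjecture for $n\ge2$.
\end{rem}

\section{Preliminaries}

We write $D,\Delta_0$ for the Euclidean derivative and Laplacian, and $\n,\Delta$
for the gradient and Laplacian of a surface. A \emph{rescaling} of $\Si$ is its
image under a translation and a dilation. The letter $C$ denotes constants
depending only on $\Th$.

A set $S$ has \emph{area ratios at most} $\Lambda$ if
$\Hm^2(S\cap B_r(x))\le\Lambda r^2$ for all $x$ and $r$. By the monotonicity
formula \cite{si}, a rescaling of $\Si$ has area ratios at most $\pi\Th$, and it
has area at least $\pi r^2$ in each ball of radius $r$ centered on it. By the mean
value and Caccioppoli inequalities, the $L^2$ norm of a harmonic function in a ball
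controls its supremum and its energy in smaller balls.

\subsection{Tangent cones and geodesic nets}
A tangent cone $\C$ of $\Si$ at infinity is a varifold limit of $r_j^{-1}\Si$ with
$r_j\to\infty$. It is a stationary integral cone of density $\Th$. By Allard-Almgren
\cite{aa}, its link $\Gamma$ is a finite union of geodesic arcs $e$, with lengths
$\ell_e$ and constant integer multiplicities $\theta_e$. We count as vertices only
the points where at least three arcs meet. At each vertex, the unit tangents of the
arcs, weighted by $\theta_e$, add up to zero. The open planar sector $F_e$ over $e$
is a \emph{face} of $\C$, and the ray through a vertex is a \emph{singular ray}.

A \emph{book} is a stationary varifold $\sum_{i=1}^m\theta_i|H_i|$, where $m\ge3$,
the $\theta_i$ are positive integers, and the $H_i$ are distinct half-planes with a
common boundary line. We also call the $H_i$ faces. Near a nonzero point of a
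singular ray, $\C$ coincides with a book.

There is a continuous $1$-homogeneous function on $\R^3$, linear on each component
of $\R^3\setminus\operatorname{spt}\C$, whose gradient increases by $\theta_e\mathbf
n$ when $F_e$ is crossed in the direction of its unit normal $\mathbf n$. Indeed,
the balancing condition says that these jumps add up to zero around each singular
ray. This function is convex, so it is the support function of a polytope $P$. The
faces $F_e$ are the normal cones of the edges of $P$, and these edges have lengths
$\theta_e$. Hence $\Gamma$ is connected, and there are three cases.
\begin{enumerate}
\item $\dim P=1$, and $\C$ is supported in a plane.
\item $\dim P=2$, and $\C$ is a book.
\item $\dim P=3$, $\C$ is not cylindrical, and $\ell_e<\pi$ for all $e$.
\end{enumerate}

Let $H^1(\Gamma)$ be the space of continuous functions on $\Gamma$ which are $H^1$
on each arc. Let $0=\alpha_0^2<\alpha_1^2\le\alpha_2^2\le\cdots$ be the eigenvalues
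of the form $\int_\Gamma\theta(\psi')^2$ on $H^1(\Gamma)$ with respect to
$\int_\Gamma\theta\psi^2$, and let $\psi_k$ be orthonormal eigenfunctions. The next
lemma is derived in the Appendix.

\begin{lem}\label{spec}
In cases (2) and (3), $\alpha_1=1$. The multiplicity of this eigenvalue is the
number of faces in case (2), and is $3$ in case (3).
\end{lem}

\subsection{Limits of functions}
Let rescalings $\Si_j$ converge in an open set $U$ to $V$, which is a tangent cone
or a book. Let $f_j:\Si_j\cap U\to\R^k$ be smooth, with $|f_j|$ and
$\int|\n f_j|^2$ locally bounded uniformly in $j$. After passing to a subsequence,
there are probability measures $\nu_x$ on $\R^k$ such that
$$\int_{\Si_j}\Phi(x,T_x\Si_j,f_j)\to\int\!\!\int\Phi(x,T_xV,t)\,d\nu_x(t)\,d\|V\|(x)$$
for all continuous $\Phi$ with compact support in $x$. We call $\nu_x$ the
\emph{Young measure} of $(f_j)$, and put $\lan g\ran(x)=\int g\,d\nu_x$.

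\begin{lem}\label{young}
(i) For $g\in C^1(\R^k)$, the function $\lan g\ran$ is $H^1$ on each face, locally
in $U$ up to the boundary of the face. The measures
$\n(g\circ f_j)\,\Hm^2\llcorner\Si_j$ converge weakly to $\n\lan g\ran\,\|V\|$, and
\begin{equation}\label{ibp}
\int\lan g\ran\operatorname{div}_VX\,d\|V\|=-\int\n\lan g\ran\cdot X\,d\|V\|
\qquad\text{for }X\in C^1_c(U,\R^3).
\end{equation}
(ii) On a face of multiplicity $\theta$, almost every $\nu_x$ is supported on at
most $\theta$ points.
\end{lem}
\begin{proof}
By the Cauchy-Schwarz inequality, any weak limit of the measures in (i) has the form
$Y\|V\|$ with $Y\in L^2_{loc}(\|V\|)$. Since
$\int_{\Si_j}\operatorname{div}(g(f_j)X)=0$, we get \eqref{ibp} with $Y$ in place of
$\n\lan g\ran$. Taking $X$ supported near one face, and tangent or normal to it,
shows that $Y=\n\lan g\ran$.

For (ii), let first $k=1$, and work in a small ball centered on the face. By the
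co-area formula and Fatou's lemma, for almost every $t$ the integral varifolds
$|\{f_j>t\}|$ have bounded first variation along a subsequence. For all but
countably many $t$ they converge to the face with multiplicity
$\theta\nu_x((t,\infty))$. This is an integer almost everywhere, by Allard's
compactness theorem \cite[\S42]{si}. Using a countable dense set of $t$, we obtain
the claim. For general $k$, apply this to $a\cdot f_j$ with $a\in\mathbb Q^k$. Any
$\theta+1$ distinct points are separated by one of these functionals.
\end{proof}

\section{Capacity estimates on minimal surfaces}

We show that a set of small capacity in a rescaling of $\Si$ can be cut off by an
ambient function which has small energy on \emph{every} surface with bounded area
ratios.

For $x,y\in B_4$ and $0\le\tau\le1$, put
$$d_\tau(x,y)=(|x-y|^2+\tau^2)^{1/2},\qquad k_\tau=\log(20/d_\tau)\ge\tfrac12 .$$
If $S$ has area ratios at most $\Lambda$, then
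\begin{equation}\label{schur}
\int_{S\cap B_4}\frac{d\Hm^2(y)}{d_\tau(x,y)\,d_\tau(x',y)}\le C\Lambda\,k_\tau(x,x').
\end{equation}
Indeed, where $|y-x|\le|y-x'|$ we have
$d_\tau(x',y)\ge\max\{|x-y|,\frac12d_\tau(x,x')\}$, and we sum over dyadic annuli
about $x$. The remaining region is symmetric.

\begin{lem}\label{cap}
Let $\Si_j$ be rescalings, and let $h_j\ge0$ be Lipschitz on $\Si_j\cap B_4$ with
$$\int_{\Si_j\cap B_4}(h_j+|\n h_j|^2)\to0 .$$
Let $K_j\subset\Si_j\cap\overline B_3$ be compact, with $h_j\ge1$ on $K_j$. Then
there are Lipschitz functions $\zeta_j:B_4\to[0,1]$ and numbers
$\varepsilon_j\to0$ such that
\begin{enumerate}
\item[(i)] $\zeta_j=0$ in a neighborhood of $K_j$;
\item[(ii)] $\int_{S\cap B_4}|\n\zeta_j|^2\le\Lambda\varepsilon_j$ for every surface
$S$ with area ratios at most $\Lambda$;
\item[(iii)] $L(\{\zeta_j<\frac12\})$ has measure at most $\varepsilon_j$ for every
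$1$-Lipschitz $L:B_4\to\R$.
\end{enumerate}
\end{lem}
\begin{proof}
We may assume $K_j\ne\emptyset$. For $x\in K_j$, the monotonicity formula with
weight $h_j$ gives
$$\frac{d}{d\rho}\Big(\rho^{-2}\int_{\Si_j\cap B_\rho(x)}h_j\Big)
\ge-\rho^{-3}\int_{\Si_j\cap B_\rho(x)}|y-x|\,|\n h_j| .$$
Integrating over $0<\rho<1$, we get
$$\pi\le\int_{\Si_j\cap B_4}h_j+\frac12\int_{\Si_j\cap B_4}\frac{|\n h_j|(y)}{|x-y|}.$$
Integrate this against a probability measure $\mu$ on $K_j$, and use the
Cauchy-Schwarz inequality and \eqref{schur}. This gives
$$\pi\le\|h_j\|_{L^1}+C\|\n h_j\|_{L^2}\Big(\iint k_0\,d\mu\,d\mu\Big)^{1/2}.$$
So the infimum of $\iint k_0\,d\mu\,d\mu$ over all such $\mu$ tends to infinity
with $j$.

For fixed $j$, the minimum of $\iint k_\tau\,d\mu\,d\mu$ increases to this infimum
as $\tau\downarrow0$, by weak compactness and monotone convergence. Hence we can
choose $\tau=\tau_j>0$ so that the minimum $m_j$ tends to infinity. Let $\mu_j$
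attain it, and put $U_j=\int k_\tau(\cdot,y)\,d\mu_j(y)$. Varying $\mu_j$ towards a
Dirac mass shows that $U_j\ge m_j$ on $K_j$. Set
$$\zeta_j=(1-2U_j/m_j)^+ .$$
Then (i) holds. Since $|DU_j|\le\int d_\tau^{-1}d\mu_j$, \eqref{schur} gives
$\int_{S\cap B_4}|DU_j|^2\le C\Lambda m_j$, which proves (ii).

Finally, $U_j(x)\le G(L(x))$, where $G(z)=\int\log(20/|z-L(y)|)\,d\mu_j(y)$. The
function $G$ is positive on the interval $L(B_4)$, and its integral there is at
most $C$. As $U_j>m_j/4$ on $\{\zeta_j<\frac12\}$, (iii) follows from Chebyshev's
inequality.
\end{proof}

\section{Indecomposability along a singular line}

Embeddedness enters through the following two lemmas. In both, $\Si'$ is a
rescaling of $\Si$. It separates $\R^3$ into two components.

\begin{lem}\label{reilly}
Let $q\in C^\infty_c(\Si')$ and
$F(x)=-\frac1{4\pi}\int_{\Si'}q(y)|x-y|^{-1}$. For every nonnegative
$\phi\in C_c^\infty(\R^3)$,
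\begin{equation}\label{rei}
\int_{\R^3}\big(D^2\phi(DF,DF)-|DF|^2\Delta_0\phi\big)\,dx\le2\int_{\Si'}F\,\Delta(\phi q).
\end{equation}
\end{lem}
\begin{proof}
The single layer potential $F$ is continuous, harmonic off $\Si'$, and smooth up to
$\Si'$ from each side. Let $\mathbf n$ be a unit normal, and let $[\,\cdot\,]$
denote the jump in the direction of $\mathbf n$. Then $[DF]=q\mathbf n$. Put
$T=DF\otimes DF-|DF|^2I$. Off $\Si'$,
$$X:=\operatorname{div}T=-D^2F\,DF,\qquad\operatorname{div}X=-|D^2F|^2 .$$
Two integrations by parts on each side give
$$\int_{\R^3}T:D^2\phi=-\int_{\R^3\setminus\Si'}\phi|D^2F|^2
+\int_{\Si'}\big(\phi[X\cdot\mathbf n]-[T\mathbf n]\cdot D\phi\big).$$
We have $[T\mathbf n]=q\n F$. Since $\Si'$ is minimal,
$D^2F(\mathbf n,\mathbf n)=-\Delta F$ on both sides. Thus
$$X\cdot\mathbf n=F_{\mathbf n}\Delta F-\n F_{\mathbf n}\cdot\n F
+(D_{\n F}\mathbf n)\cdot\n F,$$
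and $[X\cdot\mathbf n]=q\Delta F-\n q\cdot\n F$. The surface integral therefore
equals
$$\int_{\Si'}\big(\phi q\Delta F-\n(\phi q)\cdot\n F\big)
=2\int_{\Si'}F\Delta(\phi q).\qedhere$$
\end{proof}

\begin{lem}\label{barrier}
Let $f$ be smooth on $\Si'\cap B_5$ with regular value $0$, and let
$K=\{f=0\}\cap\overline B_3$. There is a smooth, two-sided, stable minimal surface
$S$, properly embedded in $B_3\setminus K$ and with area ratios at most $C$, which
meets every path in $B_3\setminus K$ from $\{f>0\}$ to $\{f<0\}$.
\end{lem}
\begin{proof}
Let $W$ be a component of $\R^3\setminus\Si'$. Let $G$ be a thin collar of finite
perimeter in $\R^3\setminus\overline W$, which fills $\R^3\setminus\overline W$ near
each point of $\{f>0\}\cap\overline B_3$ and is empty near each point of
$\{f<0\}\cap\overline B_3$. Let $E$ minimize perimeter among the sets with
$E\setminus(W\cap B_3)=G$. Write $\p E$ for the support of its perimeter measure,
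and put
$$S_W=(\p E\cap\overline W\cap B_3)\setminus K .$$

Near a point of $(\Si'\cap B_3)\setminus K$, either $E$ or its complement lies in
$W$ and minimizes perimeter among subsets of $W$. There $\Si'$ is a minimal graph,
so $W$ is locally minimizing, and intersecting a competitor with $W$ does not
increase its perimeter. Hence $E$ is locally minimizing without constraint, as it
also is in $W\cap B_3$. So $S_W$ is a smooth minimal surface, properly embedded in
$B_3\setminus K$.

By the maximum principle, a component of $S_W$ either lies in $W$ or is a component
of $(\Si'\cap B_3)\setminus K$. It is stable in both cases. In the second case this
is because a first Dirichlet eigenfunction of the Jacobi operator has a sign, so it
gives an admissible variation into $W$. Comparing $E$ with
$E\setminus(W\cap B_3\cap B_r(x))$ gives
$\Hm^2(S_W\cap B_r(x))\le(4+\Th)\pi r^2$.

A point of $\{f>0\}\cap B_3$ not on $S_W$ is interior to $E$, and a point of
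$\{f<0\}\cap B_3$ not on $S_W$ is exterior to $E$. Thus $S_W$ meets every path in
$(\overline W\cap B_3)\setminus K$ between these two sets.

Let $S$ be the union of the surfaces $S_W$ for the two choices of $W$. Any two of
their components are disjoint or equal, so $S$ is embedded. A path as in the
statement contains a subpath from $\{f>0\}$ to $\{f<0\}$ lying in the closure of one
component of $\R^3\setminus\Si'$. Hence it meets $S$.
\end{proof}

We can now prove the key result of the paper.

\begin{pro}\label{tie}
Let rescalings $\Si_j$ converge in $B_5$ to a book whose boundary line passes
through the origin. Let $f_j$ be smooth, uniformly bounded functions on
$\Si_j\cap B_5$ with
\begin{equation}\label{small}
\int_{\Si_j\cap B_5}\big(|\n f_j|^2+|\Delta f_j|\big)\to0 .
\end{equation}
Then $\inf_{c\in\R}\int_{\Si_j\cap B_4}|f_j-c|\to0$.
\end{pro}
\begin{proof}
Write $x=(x',x_3)$ and $H_i=\{(sw_i,z):s\ge0,\ z\in\R\}$, where the $w_i$ are unit
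vectors in $\R^2$. We may assume that $w_1,w_2$ are linearly independent. It
suffices to show that the Young measure of any subsequence is a fixed Dirac mass.
By Lemma \ref{young} and \eqref{small}, $\nu_x$ is a constant measure $\nu_i$ on
$H_i\cap B_5$, and
\begin{equation}\label{bal}
\sum_ia_iw_i=0,\qquad a_i:=\theta_i\int g\,d\nu_i,
\end{equation}
for every $g\in C^\infty(\R)$.

\medskip
\emph{Step 1: the measures $\nu_i$ are equal.} Fix $g$, and subtract a constant
from it so that $\sum a_i=0$. We have to show that all $a_i$ vanish. Take
$\eta\in C^\infty_c(B_4)$ with $\eta=1$ on $B_3$. Let $F_j$ be the potential of
$\eta\,g(f_j)$ on $\Si_j$ as in Lemma \ref{reilly}, and let $F$ be the potential of
$\eta\sum a_i\Hm^2\llcorner H_i$.

The bound on area ratios shows that $F_j\to F$ uniformly on $B_3$, and that
$$|DF_j|\le C\sup|\eta\,g(f_j)|\,\log\big(20/\operatorname{dist}(\cdot,\Si_j\cap B_4)\big)
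\quad\text{on }B_3 .$$
By the upper and lower area bounds, the $t$-neighborhood of $\Si_j$ has volume at
most $Ct$ in $B_3$. So $DF_j$ is bounded in $L^3(B_3)$. It converges pointwise to
$DF$ off $\bigcup H_i$, hence in $L^2(B_3)$. For $\phi\in C_c^\infty(B_3)$,
\eqref{small} gives $\Delta(\phi g(f_j))-g(f_j)\Delta\phi\to0$ in $L^1$. Therefore,
for $\phi\ge0$, \eqref{rei} passes to the limit:
\begin{equation}\label{reilim}
\int_{\R^3}\big(D^2\phi(DF,DF)-|DF|^2\Delta_0\phi\big)
\le2\sum_ia_i\int_{H_i}F\,\Delta_{H_i}\phi .
\end{equation}

Use polar coordinates $(s,\vartheta)$ in the $x'$-plane, and let $\vartheta_i$ be
the argument of $w_i$. By \eqref{bal}, there is a $2\pi$-periodic solution of
$$\omega''+\omega=\sum_ia_i\delta_{\vartheta_i}.$$
Then $F-s\,\omega(\vartheta)$ is harmonic in $B_3$. Again by \eqref{bal},
\eqref{reilim} is unchanged if a constant is added to $F$. So it also holds for
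$\rho^{-1}(F(\rho x)-F(0))$ when $0<\rho<1$. Letting $\rho\to0$, and adding a first
harmonic to $\omega$, we obtain \eqref{reilim} for $F=s\,\omega(\vartheta)+bx_3$
with some $b\in\R$.

Take $\phi=\phi_1(s)\phi_2(x_3)$, with $\phi_1(0)=1$, $\int\phi_2=1$ and $\phi_2$
even. The terms containing $b$ or an $x_3$-derivative of $\phi$ integrate to zero.
The left side of \eqref{reilim} becomes
$$\int_0^{2\pi}\!\!\int_0^\infty\Big(-\phi_1''(\omega')^2-\frac{\phi_1'}s\omega^2\Big)s\,ds\,d\vartheta
=\int_0^{2\pi}\big(\omega^2-(\omega')^2\big)=:Q .$$
The right side becomes $2\sum a_i\omega(\vartheta_i)=2Q$. Hence $Q\ge0$. But
$\int_0^{2\pi}\omega=\sum a_i=0$. By Wirtinger's inequality, $\omega$ is a first
harmonic, and so all $a_i$ vanish.

\medskip
\emph{Step 2: the common measure $\nu$ is a Dirac mass.} Suppose not. Choose a
common regular value $t$ of the $f_j$ such that $\nu(\{t\})=0$ and
$0<\nu((t,\infty))<1$. Put $K_j=\{f_j=t\}\cap\overline B_3$. If $\delta_j\to0$
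slowly enough, then $h_j=(1-|f_j-t|/\delta_j)^+$ satisfies the hypotheses of Lemma
\ref{cap}. Let $\zeta_j$ be given by that lemma, and let $S_j$ be given by Lemma
\ref{barrier} for $f_j-t$. Let $A$ be the second fundamental form of $S_j$. The
stability inequality, applied to $\zeta_j$ times a fixed cut-off function, gives
\begin{equation}\label{stab}
\int_{S_j\cap B_2}\zeta_j^2|A|^2\le C\qquad\text{for large }j.
\end{equation}

Fix a small $\rho>0$, and consider the slices
$$\gamma_{j,z}=\{x':|x'|<\rho,\ (x',z)\in S_j\},\qquad|z|<1 .$$
For almost every $z$ the slice is transverse, and its curvature satisfies
$\kappa\le|A|/|\n x_3|$. The area of $S_j$ in $\{|x'|<\rho,\ |x_3|<1\}$ is at most
$C\rho$. The co-area formula and \eqref{stab} then give
$$\int_{-1}^1\Hm^1(\gamma_{j,z})\,dz\le C\rho,\qquad
\int_{-1}^1\int_{\gamma_{j,z}}\zeta_j\kappa\,dz\le C\sqrt\rho .$$
Together with Lemma \ref{cap}(iii), this shows that for large $j$ there is a set of
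heights $z\in(-1,1)$, of measure at least $1$, for which the slice is transverse,
the plane $\{x_3=z\}$ misses $K_j$, and
\begin{equation}\label{slice}
\Hm^1(\gamma_{j,z})\le C\rho,\qquad\int_{\gamma_{j,z}}\kappa\le C\sqrt\rho .
\end{equation}

Next we locate the slices. Let $y=sw_i$ with $0\le s\le\rho/2$. Take a smooth
$\chi(x')\ge0$ supported in the disk $\{|x'-y|<\rho^2\}$, with $\chi(y)>0$. Take a
smooth $g\ge0$ supported in $(t,\infty)$, with $\int g\,d\nu>0$. Put
$$m_j(z)=\int_{\Si_j\cap\{x_3=z\}}\chi\,g(f_j)\,|\n x_3| .$$
By the co-area formula, $m_j$ converges weakly on $(-1,1)$ to a positive constant.
Since $x_3$ is harmonic, for $\xi\in C^\infty_c(-1,1)$ we have
$$\int m_j\xi'\,dz=-\int_{\Si_j}\xi(x_3)\,\n(\chi\,g(f_j))\cdot\n x_3 .$$
So $m_j$ is bounded in $BV$, and the convergence holds in $L^1$. Hence, outside a
set of heights whose measure tends to zero, $\{f_j>t\}$ meets the horizontal disk of
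radius $\rho^2$ about $(y,z)$. The same is true of $\{f_j<t\}$. If this disk misses
$K_j$, then a segment in it joins the two sets, and so the disk meets $S_j$.

Apply this to finitely many points $y$. For each small $\rho$, we find $j$ and $z$
such that $\gamma^\rho=\rho^{-1}\gamma_{j,z}$ is a properly embedded $1$-manifold in
the unit disk, has length at most $C$ and total curvature at most $C\sqrt\rho$, and
passes within $2\rho$ of every point of the segments $[0,\frac12]w_1$ and
$[0,\frac12]w_2$.

For small $\rho$, $\gamma^\rho$ has no closed component. So the components meeting
the disk of radius $\frac34$ have length at least $\frac12$, and their number is
bounded. Along a sequence $\rho\to0$, they converge in $C^1$ to finitely many
straight chords, whose union contains both segments. One of these chords lies on
$\R w_1$ and another on $\R w_2$. They cross transversally at the origin, so two
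distinct components of $\gamma^\rho$ intersect for small $\rho$. This contradicts
the embeddedness of $S_j$.
\end{proof}

\section{Harnack's inequality on large balls}

From now on, $\Si$ is non-planar at infinity.

\begin{proof}[Proof of Theorem \ref{main3}]
Suppose the theorem is false. Then there are $r_j\to\infty$ and positive harmonic
functions $v_j$ on $\Si_j\cap B_6$, where $\Si_j=r_j^{-1}\Si$, such that
$$\inf_{\Si_j\cap B_1}v_j=1,\qquad M_j:=\sup_{\Si_j\cap B_1}\log v_j\to\infty .$$
We may assume that $\Si_j$ converges to a tangent cone $\C$. Testing
$\Delta\log v_j=-|\n\log v_j|^2$ with the square of a cut-off function gives
$\int_{\Si_j\cap B_5}|\n\log v_j|^2\le C$. Take a smooth $g$ with $g=0$ on
$(-\infty,0]$ and $g=1$ on $[1,\infty)$. Then $f_j=g(M_j^{-1}\log v_j)$ satisfies
\eqref{small}.

By Lemma \ref{young}, the Young measure of a subsequence is constant on each face of
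$\C$ in $B_5$. Apply Proposition \ref{tie} in a small ball about a point of a
singular ray. It shows that the Young measure is the same Dirac mass on all faces
adjacent to that ray. Every face is adjacent to a singular ray, and $\Gamma$ is
connected. Hence $\int_{\Si_j\cap B_4}|f_j-c|\to0$ for one constant $c$.

By the maximum principle, $f_j$ takes both values $0$ and $1$ on
$\Si_j\cap\p B_s$ for every $s\in[1,3]$. So, with $h_j=2|f_j-c|$, the set
$K_j=\{h_j\ge1\}\cap\overline B_3$ meets each of these spheres. This contradicts
Lemma \ref{cap}(i) and (iii) with $L=|x|$.
\end{proof}

\section{A Liouville theorem for sublinear growth}

For a function $u$ on $\Si$, or on a rescaling, put
$$I_r(u)=r^{-2}\min_{c\in\R}\int_{\Si\cap B_r}(u-c)^2 .$$
Let $\Si_j=r_j^{-1}\Si\to\C$, and let $u_j$ be harmonic on $\Si_j\cap B_1$ with
$\int_{\Si_j\cap B_1}u_j^2\le1$. Pass to a subsequence with Young measure $\nu_x$ in
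$B_1$. Denote its mean and its standard deviation by
$$\bar u=\lan t\ran,\qquad\sigma=\big(\lan t^2\ran-\bar u^2\big)^{1/2}.$$
These are locally bounded in $B_1$. For $0<s<1$,
\begin{equation}\label{Ilim}
I_s(u_j)\to I(s):=s^{-2}\min_{c\in\R}\int_{B_s}\big((\bar u-c)^2+\sigma^2\big)\,d\|\C\|,
\end{equation}
and $I(s)\le s^{-2}$. By Lemma \ref{young}, $\bar u$ and $\sigma^2$ are $H^1$ on
each face in $B_s$.

\begin{lem}\label{trace}
On each singular ray, the traces of $\bar u$ from the adjacent faces agree, and the
traces of $\sigma^2$ vanish.
\end{lem}
\begin{proof}
We may assume that $|\n u_j|^2\Hm^2\llcorner\Si_j$ converges weakly in $B_1$. Let
$x\ne0$ be a point of a singular ray which is not an atom of the limit. We claim
that
\begin{equation}\label{leb}
\inf_c\ \rho^{-2}\int_{B_\rho(x)}\lan|t-c|\ran\,d\|\C\|\to0\qquad\text{as }\rho\to0 .
\end{equation}
Otherwise this quantity is at least $\varepsilon>0$ along a sequence $\rho_l\to0$.
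Choose $j_l$ large, and consider $u_{j_l}$ on $4\rho_l^{-1}(\Si_{j_l}-x)$. These
surfaces converge to a book. The functions are bounded and harmonic. Their energy in
$B_5$ tends to zero, because energy is scale invariant and $x$ is not an atom. Their
$L^1$ distance from the constants in $B_4$ stays bounded below. This contradicts
Proposition \ref{tie}.

At almost every boundary point of a face, the trace of an $H^1$ function is the
limit of its averages over half-disks. So the lemma follows from \eqref{leb}.
\end{proof}

\begin{lem}\label{sub}
On each face in $B_1$, $\bar u$ is harmonic and $\sigma$ is subharmonic. Moreover,
\begin{equation}\label{fourier}
\bar u(sy)=\sum_{k\ge0}c_ks^{\alpha_k}\psi_k(y)\qquad\text{for }0<s<1,\ y\in\Gamma .
\end{equation}
\end{lem}
\begin{proof}
By Lemma \ref{young}(i), $\int\n\bar u\cdot\n\phi\,d\|\C\|=0$ for all
$\phi\in C_c^1(B_1)$. In particular, $\bar u$ is harmonic on each face. The
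functions which are smooth on the arcs and constant near the vertices are dense in
$H^1(\Gamma)$, and they extend smoothly to $S^2$. So we may take
$\phi=\xi(s)\psi_k(y)$ with $\xi\in C_c^\infty(0,1)$. By Lemma \ref{trace},
$\bar u(s\,\cdot)\in H^1(\Gamma)$ for almost every $s$. It follows that the $k$-th
Fourier coefficient $b(s)$ of $\bar u(s\,\cdot)$ solves
$b''+b'/s=\alpha_k^2b/s^2$. It is bounded near $0$, which proves \eqref{fourier}.

Now work near a point of a face of multiplicity $\theta$. Extend $\bar u$ to be
constant in the normal direction, and put $w_j=u_j-\bar u$. By minimality and
varifold convergence, $\Delta w_j\to0$ locally in $L^1$. Let $g=\sigma^2$, and let
$\phi\ge0$ be a test function. The Young measure of $(w_j)$ has second moment $g$.
Hence, with the integrals on the left taken over the face,
$$\theta\int g\phi=\lim\int_{\Si_j}\phi\,w_j^2,\qquad
\theta\int\phi\n g=2\lim\int_{\Si_j}\phi\,w_j\n w_j,$$
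$$\theta\int g\Delta\phi=2\lim\int_{\Si_j}\phi|\n w_j|^2 .$$
Take for $\phi$ the translates of a mollifier. By the Cauchy-Schwarz inequality, the
mollified function $g_\delta$ satisfies $\Delta g_\delta\ge0$ and
$|\n g_\delta|^2\le2g_\delta\Delta g_\delta$. Thus
$(g_\delta+\varepsilon)^{1/2}$ is subharmonic. Let $\delta,\varepsilon\to0$.
\end{proof}

\begin{pro}\label{mono}
The function $I(s)/s^2$ is nondecreasing on $(0,1)$. In particular
$I(\frac12)\le\frac14$. If $I(\frac12)=\frac14$, then
\begin{enumerate}
\item[(i)] $\bar u(sy)=c+s\psi(y)$, where $c$ is a constant and $\psi$ lies in the
eigenspace of $\Gamma$ with eigenvalue $1$;
\item[(ii)] $\sigma=0$ on each face with $\ell_e<\pi$;
\item[(iii)] $\sigma$ is a constant multiple of $\operatorname{dist}(\cdot,\p F_e)$
on each face with $\ell_e=\pi$.
\end{enumerate}
\end{pro}
\begin{proof}
Use polar coordinates $(s,\vartheta)$ on $F_e$, with $0<\vartheta<\ell_e$, and put
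$\beta=\pi/\ell_e\ge1$. The function $\sigma^2$ is subharmonic and $H^1$, with zero
trace on the two sides of $F_e$. Comparison with harmonic functions on half-disks
shows that $\sigma$ tends to zero at these sides. Since $\sigma$ is locally bounded
and subharmonic, the maximum principle gives, for $s<r<1$,
\begin{equation}\label{major}
\sigma(s,\vartheta)\le\sum_{n\ge1}b_n(s/r)^{n\beta}\sin(n\beta\vartheta),
\end{equation}
where the $b_n$ are the sine coefficients of $\sigma(r,\cdot)$. So
$N_e(s)=\int_0^{\ell_e}\sigma(s,\vartheta)^2d\vartheta$ satisfies
$N_e(s)\le(s/r)^{2\beta}N_e(r)$.

By \eqref{fourier}, the minimum in \eqref{Ilim} is attained at $c=c_0\psi_0$ for
every $s$. Therefore
$$\frac{I(s)}{s^2}=\int_0^1J(s\tau)\,\tau^3\,d\tau,\qquad
J(s)=\sum_{k\ge1}c_k^2s^{2\alpha_k-2}+\sum_e\theta_e\frac{N_e(s)}{s^2}.$$
By Lemma \ref{spec} and the bound on $N_e$, every term of $J$ is nondecreasing. This
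proves the monotonicity. Since $I(s)\le s^{-2}$, we get $4I(\frac12)\le1$.

If equality holds, then $J(\tau/2)=J(\tau)$ for almost every $\tau\in(0,1)$. So $J$
is constant, and so is each of its terms. This gives (i) and (ii). When $\beta=1$,
it forces $b_n=0$ for $n\ge2$ and equality in \eqref{major}, which gives (iii).
\end{proof}

Proposition \ref{mono} applies along any sequence $r_j\to\infty$ and to any
normalized harmonic functions. By compactness, we conclude that for every
$\varepsilon>0$ there is $r_\varepsilon$ such that
\begin{equation}\label{decay}
I_{r/2}(u)\le\big(\tfrac14+\varepsilon\big)I_r(u)
\end{equation}
for all $r\ge r_\varepsilon$ and all harmonic functions $u$ on $\Si$.

\begin{proof}[Proof of Theorem \ref{main1}]
We may assume $\alpha\ge0$. Fix $x_0\in\Si$. For large $r$, apply Theorem
\ref{main3} to $v=u+c(1+6r)^\alpha+1$, and bound its infimum by $v(x_0)$. This gives
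$\sup_{\Si\cap B_r}|u|=O(r^\alpha)$, and so $I_r(u)=O(r^{2\alpha})$.

Choose $\varepsilon$ with $(\frac14+\varepsilon)4^\alpha<1$. For
$r\ge r_\varepsilon$, iterating \eqref{decay} gives
$$I_r(u)\le\big(\tfrac14+\varepsilon\big)^lI_{2^lr}(u)\to0\qquad\text{as }l\to\infty .$$
Hence $u$ is constant.
\end{proof}

\section{Harmonic functions of linear growth}

We select good scales by a determinant argument, as in \cite{cm1,li}.

\begin{proof}[Proof of Theorem \ref{main2}]
Let $\mathcal V$ be a subspace of $\mathcal L(\Si)/\R$ of finite dimension $k$. For
large $r$, $I_r$ is a positive definite quadratic form on $\mathcal V$, by unique
continuation. Let $d(r)$ be its determinant in a fixed basis. Then
$d(r)=O(r^{2k+\varepsilon})$ for every $\varepsilon>0$. So there are
$r_j\to\infty$ with
$$\liminf_{j\to\infty}\frac{d(r_j/2)}{d(r_j)}\ge4^{-k}.$$
By \eqref{decay}, each eigenvalue of $I_{r_j/2}$ with respect to $I_{r_j}$ is at
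most $\frac14+o(1)$. Hence they all tend to $\frac14$.

Choose an $I_{r_j}$-orthonormal basis of $\mathcal V$, represented by functions with
mean zero on $\Si\cap B_{r_j}$. After rescaling, it gives a harmonic map
$\mathbf u_j:\Si_j\cap B_1\to\R^k$, where $\Si_j=r_j^{-1}\Si$. Pass to a subsequence
so that $\Si_j\to\C$ and $(\mathbf u_j)$ has a Young measure $\nu_x$. For every unit
vector $a\in\R^k$, the sequence $a\cdot\mathbf u_j$ has $I(\frac12)=\frac14$. So the
equality case of Proposition \ref{mono} applies to it. Let $\psi_a$ be the
eigenfunction in (i). It extends linearly to all $a\in\R^k$.

Suppose $\C$ is not cylindrical. Then $\sigma=0$ for every $a$, by (ii). As
$I(\frac12)>0$, the map $a\mapsto\psi_a$ is injective. Lemma \ref{spec} gives
$k\le3$. Note that $3\le2\Th$, because $\C$ has density at least $\frac32$ on a
singular ray.

Suppose $\C=\sum_{i=1}^m\theta_i|H_i|$ is a book, so that $\sum\theta_i=2\Th$. By
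(iii), the covariance matrix of $\nu_x$ on $H_i$ is
$\operatorname{dist}(x,\p H_i)^2M_i$ for a constant symmetric matrix $M_i$. By Lemma
\ref{young}(ii), $M_i$ has rank at most $\theta_i-1$. As $I(\frac12)>0$, the linear
map $a\mapsto(\psi_a,M_1a,\dots,M_ma)$ is injective. Lemma \ref{spec} gives
$$k\le m+\sum_{i=1}^m(\theta_i-1)=2\Th .$$

This proves $\dim\mathcal L(\Si)\le2\Th+1$. If no tangent cone is cylindrical, then
$\dim\mathcal L(\Si)\le4$. Since $\Si$ is not a plane, the functions
$1,x_1,x_2,x_3$ are then a basis.

Finally, let $\Si$ be a symmetric saddle tower with $2N\ge4$ wings and vertical
period \cite{ka}. It is asymptotic to $2N$ distinct half-planes, so $\Th=N$. Its
quotient by the period is conformally a sphere with $2N$ punctures
$p_1,\dots,p_{2N}\in\mathbb C$, and each end is asymptotic to a flat half-cylinder.
The functions
$$\sum_ib_i\log|z-p_i|,\qquad\sum_ib_i=0,$$
lift to periodic harmonic functions of linear growth. Together with $1$ and $x_3$,
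they span a space of dimension $2N+1=2\Th+1$.
\end{proof}

\section{Appendix}

We derive Lemma \ref{spec} from the following theorem of Lov\'asz \cite{lo} and
Izmestiev \cite{iz}. Let $P\subset\R^3$ be a convex polytope with nonempty interior
and with outer unit facet normals $v_1,\dots,v_N$. For adjacent facets, let
$\theta_{ab}$ be the length of their common edge, and let $\ell_{ab}$ be the angle
between $v_a$ and $v_b$. Define a symmetric matrix by
$$M_{ab}=\frac{\theta_{ab}}{\sin\ell_{ab}}\quad(a\sim b),\qquad
M_{aa}=-\sum_{b\sim a}\theta_{ab}\cot\ell_{ab},$$
with all other entries zero. It is the Hessian of the volume of $P$ as a function of
the support numbers. Then $M$ has exactly one positive eigenvalue, and its kernel
has dimension $3$.

\begin{proof}[Proof of Lemma \ref{spec}]
In case (3), consider $\mathcal Q(\psi)=\int_\Gamma\theta((\psi')^2-\psi^2)$ on
$H^1(\Gamma)$. Since $\ell_e<\pi$, we can write uniquely $\psi=\psi^0+\psi^1$, where
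$(\psi^0)''+\psi^0=0$ on each arc and $\psi^1$ vanishes at the vertices. The two
parts are $\mathcal Q$-orthogonal, and $\mathcal Q(\psi^1)>0$ unless $\psi^1=0$. If
$\xi_a=\psi(v_a)$, then
$$\mathcal Q(\psi^0)=\sum_{\{a,b\}:\,a\sim b}\theta_{ab}\,
\frac{(\xi_a^2+\xi_b^2)\cos\ell_{ab}-2\xi_a\xi_b}{\sin\ell_{ab}}=-\xi^TM\xi .$$
So $\mathcal Q$ has index $1$ and nullity $3$. That is, $\alpha_1=1$ with
multiplicity $3$.

In case (2), $\Gamma$ consists of $m$ half great circles with common endpoints, each
parametrized by $[0,\pi]$. The space $H^1(\Gamma)$ splits orthogonally, for both
forms, into two subspaces. The first consists of the functions which are the same on
all arcs, and gives the Neumann spectrum $0,1,4,\dots$ of $[0,\pi]$. The second
consists of the functions whose weighted sum over the arcs vanishes. These vanish at
both vertices, and give $m-1$ copies of the Dirichlet spectrum $1,4,\dots$. So
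$\alpha_1=1$ with multiplicity $m$.
\end{proof}

\end{document}
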